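\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\rd}{{\rr^3}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\diver}{\mathrm{div}}
\newcommand{\raa}{a^{1/2}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\jb}[1]{\langle #1\rangle}
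\newcommand{\step}[1]{\smallskip{\it Step #1.}}

\begin{document}

\title[Optimal propagation of chaos for the Landau equation]
{Optimal time-uniform propagation of chaos for the Landau equation with hard potentials and Maxwell molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kac's conservative particle system for the homogeneous Landau equation with exponent $\gamma\in[0,1]$. If the initial law has a moment of order larger than $4+2\gamma$, we show that the $N$ particles can be coupled with $N$ independent Landau processes, with a mean square error per particle of order $1/N$ plus the initial error, uniformly in time. If all its moments are finite, the supremum over time of the mean squared Wasserstein distance between the empirical measure and the solution is exactly of order $N^{-2/3}$ plus the initial error. Both rates are optimal. No entropy, regularity or exponential moment is needed, and the initial configuration is arbitrary. The proof uses the square root of the full diffusion matrix of the system, a bounded weight of Povzner type, and finitely many modes of the linearized operator.
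\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Landau equation}
We are interested in the equation
\begin{equation}\label{LE}
\partial_t f_t(v)=\frac12\diver_v\Big(\int_\rd a(v-v_*)[f_t(v_*)\nabla f_t(v)-f_t(v)\nabla f_t(v_*)]\,dv_*\Big),
\end{equation}
where $a(v)=|v|^\gamma(|v|^2\Id-v\otimes v)$. It governs the law of the velocities in a spatially homogeneous plasma. Throughout, either $\gamma=0$ (Maxwell molecules) or $\gamma\in(0,1]$ (hard potentials). Fournier and Guillin \cite{fg} obtained a rate of convergence of Kac's particle system to \eqref{LE}, on bounded time intervals in the case of hard potentials. Our purpose is to find the true rate and to prove that it holds for all times.

\subsection{Notation}
Let $\cP_q$ be the set of probability measures $g$ on $\rd$ such that $m_q(g)=\int|v|^qg(dv)$ is finite. We write $g(\varphi)=\int\varphi\,dg$ and $\jb v=(1+|v|^2)^{1/2}$. The Wasserstein distance of order $p$ on a Euclidean space is $\cW_p$; it is never normalized by the dimension. For a matrix $A$, we put $\|A\|^2=\Tr AA^*$, and $S_n^+$ is the set of symmetric nonnegative $n\times n$ matrices.

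We set $b(v)=\diver\,a(v)=-2|v|^\gamma v$ and $\sigma(v)=a(v)^{1/2}$. For a signed measure $g$, let $a(g,v)=\int a(v-v_*)g(dv_*)$, and similarly for $b(g,v)$. For $g\ge0$, $\raa(g,v)$ is the symmetric square root of $a(g,v)$. Finally,
$$L\varphi(v,v_*)=\tfrac12\Tr\big(a(v-v_*)\nabla^2\varphi(v)\big)+b(v-v_*)\cdot\nabla\varphi(v).$$

We call $g\in\cP_2$ \emph{normalized} if it is centered and $m_2(g)=3$. An example is the standard Gaussian law $\cM$. An affine change of velocities and a linear change of time reduce any initial condition to a normalized one, except Dirac masses, which are stationary.

\subsection{Well-posedness}
A weak solution to \eqref{LE} is a family $(f_t)_{t\ge0}\subset\cP_2$ such that $m_2(f_t)\le m_2(f_0)$, $t\mapsto m_{2+\gamma}(f_t)$ is locally integrable, and $f_t(\varphi)=f_0(\varphi)+\int_0^tf_s^{\otimes2}(L\varphi)ds$ for all $\varphi\in C^2_b(\rd)$. We use the following known facts.

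\begin{thm}\label{known}
Let $\gamma\in[0,1]$, $q>2$ and $f_0\in\cP_q$. There is a unique weak solution starting from $f_0$. It preserves momentum and energy, and $\sup_tm_q(f_t)$ is bounded in terms of $\gamma$, $q$ and an upper bound of $m_q(f_0)$. If $\gamma>0$, each moment of $f_t$ is bounded on $[t_0,\infty)$, for any $t_0>0$. If $f_0$ is normalized, then $\cW_2(f_t,\cM)\to0$ as $t\to\infty$.
\end{thm}

For $\gamma=0$, see Villani \cite{v} and \cite[Theorem 2 and Section 9]{fg}. For $\gamma>0$, existence and moments are due to Desvillettes and Villani \cite{dv1}, see also \cite[Proposition 5]{fg}. Fournier and Heydecker \cite[Theorems 8 and 5]{fh} proved uniqueness, and that $f_t$ is smooth with finite entropy for $t>0$. Convergence to $\cM$ in $L^1$ then follows from \cite{dv2} or \cite{c1}, and the moment bounds give convergence for $\cW_2$.

\subsection{The particle system}
Let $N\ge2$. Take independent three-dimensional Brownian motions $(B^{ij})_{i<j}$, and set $B^{ji}=-B^{ij}$ and $B^{ii}=0$. Kac's system $\bV_t=(V^1_t,\dots,V^N_t)$ is defined by
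\begin{equation}\label{ps}
dV^i_t=\frac1N\sum_{j=1}^Nb(V^i_t-V^j_t)dt+\frac1{\sqrt N}\sum_{j=1}^N\sigma(V^i_t-V^j_t)dB^{ij}_t .
\end{equation}
It is well-posed and a.s. preserves $\sum_iV^i_t$ and $\sum_i|V^i_t|^2$, see \cite[Proposition 3]{fg}. We only assume that $\bV_0$ is square integrable and independent of the Brownian motions. We denote by $F^N_t$ the law of $\bV_t$, and we put $\mu^N_t=N^{-1}\sum_i\delta_{V^i_t}$.

\subsection{Propagation of chaos}
Our first result concerns the law of the whole system.

\begin{thm}\label{main1}
Let $\gamma\in[0,1]$, $q>4+2\gamma$, and let $f_0\in\cP_q$ be normalized. There is a constant $C$, depending only on $\gamma$, $q$ and an upper bound of $m_q(f_0)$, such that for all $N\ge2$ and all $F_0^N$,
$$\sup_{t\ge0}\cW_2^2(F^N_t,f_t^{\otimes N})\le C\big(1+\cW_2^2(F^N_0,f_0^{\otimes N})\big).$$
\end{thm}

Thus if $F^N_0=f_0^{\otimes N}$, the law of $k$ particles is within $C\sqrt{k/N}$ of $f_t^{\otimes k}$. Moreover, $\mu^N_t$ is within $CN^{-1/2}$, in quadratic mean, of the empirical measure of an i.i.d. sample of $f_t$.

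\begin{rk}
The bound of Theorem \ref{main1} is of optimal order. Let $f_0$ be carried by the sphere of radius $\sqrt3$ and let $F^N_0=f_0^{\otimes N}$. Then $|\bV_t|=\sqrt{3N}$ a.s. The central limit theorem under $f_t^{\otimes N}$ gives $\liminf_N\cW_2^2(F^N_t,f_t^{\otimes N})\ge(m_4(f_t)-9)/12$, and this tends to $1/2$ as $t\to\infty$.
\end{rk}

We now turn to the empirical measure.

\begin{thm}\label{main2}
Let $\gamma\in[0,1]$ and let $f_0$ be normalized. The following bounds hold for all $N\ge2$ and all $F^N_0$, with $d_N=\E[\cW_2^2(\mu^N_0,f_0)]$.

(i) If $f_0\in\cP_q$ for some $q>2$, $q\ne4$, then, with $C$ as in Theorem \ref{main1},
$$\sup_{t\ge0}\E[\cW_2^2(\mu^N_t,f_t)]\le C\big(d_N+N^{-1/2}+N^{-(q-2)/q}\big).$$

(ii) If all the moments of $f_0$ are finite, then, with $C$ depending only on $\gamma$ and $f_0$,
$$\tfrac13\big(d_N+N^{-2/3}\big)\le\sup_{t\ge0}\E[\cW_2^2(\mu^N_t,f_t)]\le C\big(d_N+N^{-2/3}\big).$$
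\end{thm}

The rate in (i) is the general rate for i.i.d. samples found in \cite[Theorem 1]{fg0}. Point (ii) determines the error up to a constant factor, for every initial configuration. We also get a stability estimate which is both Lipschitz and uniform in time.

\begin{cor}\label{stab}
Let $\gamma\in[0,1]$, $q,q'>2$, let $f_0\in\cP_q$ be normalized and let $g_0\in\cP_{q'}$. The corresponding solutions satisfy $\sup_{t\ge0}\cW_2(f_t,g_t)\le C\cW_2(f_0,g_0)$, where $C$ depends only on $\gamma$, $q$ and an upper bound of $m_q(f_0)$.
\end{cor}

For $\gamma>0$ our constants are not explicit, since the proof uses compactness. We do not know whether the threshold $4+2\gamma$ is sharp, and we have not tried to minimize the number of moments used in Theorem \ref{main2}-(ii).

\subsection{References on propagation of chaos}
The closest work is \cite[Theorem 4]{fg}. It bounds $\E[\cW_2^2(\mu^N_t,f_t)]$ by $C_\eta(d_N+N^{-1/4})^{1-\eta}$ for any $\eta\in(0,1)$, with $1/3$ in place of $1/4$ if $f_0$ has finite entropy. The particles are exchangeable, and both $f_0$ and the particles have moments of all orders. The bound is uniform in time if $\gamma=0$, through an argument of Rousset \cite{r}. If $\gamma>0$, it is local in time and requires an exponential moment of $f_0$. Theorem \ref{main2}-(ii) applies under weaker assumptions. Corollary \ref{stab} should be compared with the H\"older estimate of \cite[Theorem 2]{fg} and with the Lipschitz estimate of \cite[Theorem 8]{fh}, for a weighted cost. For $\gamma>0$, both are local in time.

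For hard potentials, convergence without a rate was later obtained by other methods, see Guo \cite{guo} and Feng and Wang \cite{fw1}. We know of no earlier time-uniform result for \eqref{ps} with $\gamma>0$.

For Maxwell molecules, the first time-uniform rate is due to Carrapatoso \cite{c2}. Recently, Feng, Liu and Wang \cite{flw} bounded the relative entropy per particle by $N^{-1/2+\eta}$, uniformly in time, for i.i.d. data with Gaussian and logarithmic derivative bounds. They deduce that $\sup_t\E[\cW_1(\mu^N_t,f_t)]\le CN^{-1/4+\eta}$. Theorem \ref{main1} and \cite{fg0} give $N^{-1/3}$ for this quantity, but we do not control the relative entropy. The Coulomb case, which is outside our scope, is treated quantitatively by Feng and Wang \cite{fw2}.

\subsection{Scheme of the proofs}
In \cite{fg}, the particles are coupled with dependent Landau processes, and a second coupling, which causes a loss, restores independence. We write instead the noise of \eqref{ps} as $\bA^{1/2}d\mathbf B$, where $\bA$ is the $3N\times3N$ diffusion matrix, and we drive independent Landau processes by the components of $\mathbf B$. The matrix $\bA^{1/2}$ is at bounded distance from a block diagonal matrix, even without ellipticity (Lemma \ref{decouple}). Symmetric square roots were used by Fournier \cite{f} for a non-conservative system. Lieb's concavity theorem allows us to use them here without the rotations of \cite{fg}.

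On bounded time intervals, large velocities are handled by a weight in the cost. The idea of producing a negative Povzner term in this way comes from Norris \cite{n} and Fournier and Heydecker \cite{fh}. Our weight is bounded, so the cost is equivalent to the quadratic one.

For large times, a Landau process in a frozen field is strictly contracting, and the field acts compactly. Up to a small error, it thus only involves finitely many modes of the linearized operator, and these decay. Deriving time-uniform chaos from the stability of the limit flow is in the spirit of Mischler and Mouhot \cite{mm} and of Delarue and Tse \cite{dt}.

The rate $N^{-2/3}$ then reduces to a matching problem for independent diffusions. We solve it by a dyadic decomposition in time. At each scale we bound a Wasserstein distance by a negative Sobolev norm, as in \cite{ast,le,pe}.

\subsection{Plan of the paper}
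Sections \ref{s2} and \ref{s3} contain preliminary estimates. The coupling is built in Section \ref{s4} and studied on bounded time intervals in Section \ref{s5}. Section \ref{s6} treats large times for Maxwell molecules, and Sections \ref{s7} and \ref{s8} for hard potentials. All the results are deduced in Section \ref{s9}, except Theorem \ref{main2}-(ii), which is proved in Section \ref{s10}.

\section{Square roots and coefficients}\label{s2}

\begin{lem}\label{roots}
Let $A,B\in S_n^+$.

(i) We have $\|A^{1/2}-B^{1/2}\|^2\le\sqrt n\,\|A-B\|$.

(ii) The map $(A,B)\mapsto\|A^{1/2}-B^{1/2}\|^2$ is convex and subadditive.

(iii) If $A-B=YB^{1/2}+B^{1/2}Y^*$, then $\|A^{1/2}-B^{1/2}\|\le3\|Y\|$. In particular, $\|A^{1/2}-B^{1/2}\|\le2\|(A-B)B^{-1/2}\|$ if $B$ is invertible.
\end{lem}

\begin{proof}
Point (i) follows from the Powers--St\o rmer inequality \cite{ps}, which bounds the left-hand side by $\Tr|A-B|$. The map in (ii) is homogeneous of degree one, and $(A,B)\mapsto\Tr A^{1/2}B^{1/2}$ is concave by Lieb's theorem \cite{lieb}.

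For (iii), note that $A+YY^*=(B^{1/2}+Y)(B^{1/2}+Y)^*$. The Araki--Yamagami inequality \cite{ay} states that $\|(SS^*)^{1/2}-(TT^*)^{1/2}\|\le\sqrt2\|S-T\|$ for square matrices $S,T$. Hence $\|(A+YY^*)^{1/2}-B^{1/2}\|\le\sqrt2\|Y\|$. By subadditivity, $\|(A+YY^*)^{1/2}-A^{1/2}\|\le\|Y\|$. For the last claim, take $Y=\frac12(A-B)B^{-1/2}$.
\end{proof}

We recall from \cite[Section 2.1]{fh} that
\begin{equation}\label{lip}
\begin{gathered}
|b(x)-b(y)|\le2(|x|^\gamma+|y|^\gamma)|x-y|,\\
\|\sigma(x)-\sigma(y)\|^2\le2\big||x|^{\gamma/2}x-|y|^{\gamma/2}y\big|^2\le4(|x|^\gamma+|y|^\gamma)|x-y|^2.
\end{gathered}
\end{equation}
By Lemma \ref{roots}-(ii), for $g,h\in\cP_{2+\gamma}$ and any coupling $R$ of $g$ and $h$,
\begin{equation}\label{convex}
\|\raa(g,v)-\raa(h,w)\|^2\le\int\|\sigma(v-y)-\sigma(w-z)\|^2R(dy,dz).
\end{equation}

\begin{lem}\label{contr}
For $g\in\cP_{2+\gamma}$, set $\kappa(g,v,w)=\frac12\int(|v-y|^\gamma+|w-y|^\gamma)g(dy)$. Then
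$$2(v-w)\cdot(b(g,v)-b(g,w))+\tfrac43\|\raa(g,v)-\raa(g,w)\|^2\le-\kappa(g,v,w)|v-w|^2.$$
\end{lem}

\begin{proof}
Let $F(x)=|x|^{\gamma/2}x$, $G(x)=|x|^\gamma x$ and $P=(x-y)\cdot(G(x)-G(y))$. The matrices $\nabla F(x)^2$ and $\nabla G(x)$ both equal $|x|^\gamma\Id$ on $x^\perp$. Their eigenvalues in the direction $x$ are $(1+\gamma/2)^2|x|^\gamma$ and $(1+\gamma)|x|^\gamma$. Since $(1+\gamma/2)^2\le\frac98(1+\gamma)$, integration along $[y,x]$ and Jensen's inequality give $|F(x)-F(y)|^2\le\frac98P$. By \eqref{lip},
$$2(x-y)\cdot(b(x)-b(y))+\tfrac43\|\sigma(x)-\sigma(y)\|^2\le-4P+3P=-P.$$
Moreover, $2P-(|x|^\gamma+|y|^\gamma)|x-y|^2=(|x|^\gamma-|y|^\gamma)(|x|^2-|y|^2)\ge0$. We conclude by \eqref{convex} with the diagonal coupling.
\end{proof}

Let $\bv\in(\rd)^N$ have empirical measure $\mu$. We denote by $\bD(\bv)$ the block diagonal matrix with blocks $a(\mu,v_i)$. The matrix $\bA(\bv)$ has the same diagonal blocks, and off-diagonal blocks $-N^{-1}a(v_i-v_j)$. It is the diffusion matrix of \eqref{ps}, so that $\bA(\bv)\in S_{3N}^+$.

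\begin{lem}\label{decouple}
For all $N\geq2$ and all $\bv$, $\|\bA(\bv)^{1/2}-\bD(\bv)^{1/2}\|^2\le216\,m_{2+\gamma}(\mu)$.
\end{lem}

\begin{proof}
We may assume that $|v_1|\le\dots\le|v_N|$. Write $a_{ij}=a(v_i-v_j)$ and $A_j=N^{-1}\sum_ia_{ij}$, and understand negative powers of $A_j$ as pseudo-inverses. Since $\ker A_j\subset\ker a_{ij}$, we have $a_{ij}A_j^{-1/2}A_j^{1/2}=a_{ij}$. Hence the matrix $Y$ with blocks $Y_{ij}=-N^{-1}a_{ij}A_j^{-1/2}\ind_{\{i<j\}}$ satisfies $\bA-\bD=Y\bD^{1/2}+\bD^{1/2}Y^*$. Since $a(x)^2=|x|^{2+\gamma}a(x)$,
$$\|Y\|^2=\frac1{N^2}\sum_{i<j}|v_i-v_j|^{2+\gamma}\,\Tr(A_j^{-1}a_{ij})\le\frac1N\sum_j(2|v_j|)^{2+\gamma}\,\Tr(A_j^{-1}A_j).$$
This is at most $24m_{2+\gamma}(\mu)$, and Lemma \ref{roots}-(iii) applies.
\end{proof}

\section{Moments, ellipticity and laws of large numbers}\label{s3}

From now on, $f_0\in\cP_q$ is normalized, with $q>2$. Unless otherwise stated, the positive constants $c,C$ depend only on $\gamma$, $q$ and an upper bound of $m_q(f_0)$. For an It\^o process $X$, \emph{drift} and \emph{bracket} refer to the time derivatives of its finite variation part and of its quadratic variation.

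\subsection{Moments}
A direct computation gives
\begin{equation}\label{ident}
\begin{gathered}
\Tr a(v-v_*)+2v\cdot b(v-v_*)=2|v-v_*|^\gamma(|v_*|^2-|v|^2),\\
a(v-v_*)v\cdot v\le|v-v_*|^\gamma|v|^2|v_*|^2.
\end{gathered}
\end{equation}
Hence for $p\ge2$, $\eta\in\{0,1\}$ and $\varphi(v)=(\eta+|v|^2)^{p/2}$,
\begin{equation}\label{povz}
L\varphi(v,v_*)\le p|v-v_*|^\gamma(\eta+|v|^2)^{p/2-1}\big(\tfrac p2|v_*|^2-|v|^2\big).
\end{equation}
For $p\ge4$ we have $m_{p-2}m_{2+\gamma}\le m_2m_{p-2+\gamma}$, by log-convexity. Using Young's inequality, we get the classical bound
\begin{equation}\label{povz2}
g^{\otimes2}(L|\cdot|^p)\le-m_{p+\gamma}(g)+C_p\qquad\text{if }p\ge4\text{ and }m_2(g)\le8,
\end{equation}
where $C_p$ depends only on $p$ and $\gamma$.

If $\gamma>0$ and $p>q$, H\"older's inequality gives $m_{p+\gamma}(f_t)\ge c_p\,m_p(f_t)^{1+\gamma/(p-q)}$. We integrate the resulting differential inequality when $p\ge4$, and interpolate for the other values of $p$. This yields
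\begin{equation}\label{create}
m_p(f_t)\le C_p(1+t^{-(p-q)_+/\gamma})\qquad\text{if }\gamma>0.
\end{equation}
The same argument with $2$ in place of $q$ bounds $\sup_{t\ge1}m_p(f_t)$ in terms of $p$ and $\gamma>0$ only.

We write $\mu_t$ for $\mu^N_t$. By It\^o's formula, for $\varphi\in C^2(\rd)$,
\begin{equation}\label{ito}
\mu_t(\varphi)\text{ has drift }\mu_t^{\otimes2}(L\varphi)\text{ and bracket at most }\frac2N\int a(\mu_t,v)\nabla\varphi\cdot\nabla\varphi\,\mu_t(dv).
\end{equation}

\begin{lem}\label{mom}
Let $\bV_0$ be deterministic, with $m_2(\mu_0)\le8$, and let $p\ge4$. If $\gamma=0$, then $\E[m_p(\mu_t)]\le m_p(\mu_0)+C_p$ for all $t\geq0$. If $\gamma>0$, then $\E[(m_p(\mu_t)-K_p)_+^2]\le C_p/N$ for all $t\ge1$. The constants $K_p,C_p$ depend only on $p$ and $\gamma$.
\end{lem}

\begin{proof}
The process $X_t=m_p(\mu_t)$ is bounded, since $N$ is fixed. By \eqref{povz2} and \eqref{ito}, its drift is at most $C_p-X_t^{1+\gamma/p}$, and its bracket is at most $C_pm_{2p+\gamma}(\mu_t)/N$. This settles the case $\gamma=0$. If $\gamma>0$, it shows that $\sup_{s\ge1/2}\E[m_p(\mu_s)]\le C_p$ for every $p\geq4$.

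Fix $t\ge1$ and set $k_s=K(s-t+1/2)^{-p/\gamma}$ for $s\in(t-1/2,t]$. For $K$ large, $k_s'\ge C_p-k_s^{1+\gamma/p}$, so the drift of $X_s-k_s$ is nonpositive when $X_s>k_s$. Hence $\frac d{ds}\E[(X_s-k_s)_+^2]\le C_p/N$. This expectation vanishes for $s$ close to $t-1/2$, and the result follows with $K_p=2^{p/\gamma}K$.
\end{proof}

\subsection{Ellipticity}
The next lemma quantifies the fact, proved in \cite{fh}, that solutions do not stay on a line.

\begin{lem}\label{ellip}
Assume that $\sup_tm_4(f_t)\le K$. There is $c>0$, depending only on $K$ and $\gamma$, such that $\int|v-z|^\gamma f_t(dz)\ge c$ and $a(f_t,v)\ge c(t\wedge1)\Id$ for all $t,v$. If $f_0$ is not carried by a line, then $a(f_t,v)\ge c'\Id$ for all $t,v$, with $c'>0$ depending on $f_0$.
\end{lem}

\begin{proof}
Let $\vartheta(x)=|x|^2/(1+|x|^2)$, so that $\vartheta(x)\le|x|^2\wedge|x|^\gamma$. By the Cauchy--Schwarz inequality,
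$$\int\vartheta(z-v)f_t(dz)\ge\frac{(3+|v|^2)^2}{\int(|z-v|^2+|z-v|^4)f_t(dz)}\ge c,$$
which proves the first claim.

Fix $v$ and a unit vector $\xi$, and let $P$ be the orthogonal projection on $\xi^\perp$. Set $\psi(z)=\vartheta(P(z-v))$, $\varphi(z)=\vartheta(z-v)\psi(z)$ and $G_t=f_t(\varphi)$. Since $a(x)\xi\cdot\xi=|x|^\gamma|Px|^2$, we have $a(f_t,v)\xi\cdot\xi\ge G_t$. Uniformly in $v$ and $\xi$,
$$\nabla\varphi=O(\sqrt\psi),\qquad\nabla^2\varphi=2\vartheta(z-v)P+O(\sqrt\psi),\qquad\psi^2\le\varphi.$$
As $\Tr(a(x)P)\ge|x|^{2+\gamma}$, it follows that
$$L\varphi(z,z_*)\ge\vartheta(z-v)|z-z_*|^{2+\gamma}-C\varphi(z)^{1/4}(1+|z|+|z_*|)^3.$$
We have $\int|z-z_*|^{2+\gamma}f_t(dz_*)\ge1$, so H\"older's inequality gives $G_t'\ge c-CG_t^{1/4}$. Thus $G_t\ge\min\{G_0+c_1t,c_2\}$ for some $c_1,c_2>0$.

Finally, $G_0\ge f_0(\psi^2)$. This is a continuous function of the line $v+\rr\xi$, and it tends to $1$ when the line goes to infinity. It is therefore bounded away from zero if no line carries $f_0$.
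\end{proof}

\subsection{The Landau process}
Consider the SDE
\begin{equation}\label{sde}
dW_t=b(f_t,W_t)dt+\raa(f_t,W_t)dB_t.
\end{equation}
By \eqref{lip} and \eqref{convex}, its coefficients are locally Lipschitz in space, uniformly in time. By \eqref{ident}, the drift of $|W_t|^2$ is at most $6|W_t|^\gamma+2m_{2+\gamma}(f_t)$. Hence \eqref{sde} has a pathwise unique global solution, and we call $P_{s,t}$ its transition kernel.

The family $(f_t)$ solves the associated Fokker--Planck equation, whose coefficients are integrable against $f_t(dv)dt$ on bounded intervals. By the superposition principle \cite[Theorem 2.5]{tr}, it is the family of marginals of a solution to \eqref{sde}. Thus $f_0P_{0,t}=f_t$, as in \cite[Proposition 10]{fg}.

\subsection{Laws of large numbers}

\begin{lem}\label{lln}
Let $W^1,\dots,W^N$ be independent, let $g$ be the average of their laws and $\nu$ their empirical measure.

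(i) Let $r\in[1,2]$, and let $\varphi$ and $\Phi$ be vector-valued functions with $\Phi(w,w)=0$ for all $w$. Then $\E|(\nu-g)(\varphi)|^r\le CN^{1-r}g(|\varphi|^r)$ and
$$\E\int|(\nu-g)(\Phi(w,\cdot))|^r\nu(dw)+\E|(\nu^{\otimes2}-g^{\otimes2})(\Phi)|^r\le CN^{1-r}g^{\otimes2}(|\Phi|^r),$$
where $C$ depends only on the dimension of the target space.

(ii) For $\eta>0$, $\Pr(\cW_2(\nu,g)>\eta)\le C/N$, where $C$ depends only on $\eta$ and on an upper bound of $m_4(g)$.
\end{lem}

\begin{proof}
The first bound is the von Bahr--Esseen inequality \cite{be}: $\E|\sum X_j|^r\le2\sum\E|X_j|^r$ for independent centered real variables. Conditionally on $W^i$, the quantity $N(\nu-g)(\Phi(W^i,\cdot))$ is a sum of $N-1$ independent centered terms, minus the integral of $\Phi(W^i,\cdot)$ against the law of $W^i$. This gives the second bound. For the third, write $\nu^{\otimes2}-g^{\otimes2}=\nu\otimes(\nu-g)+(\nu-g)\otimes g$.

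For (ii), cut the ball $\{|v|\le R\}$ into finitely many sets $Q$ of diameter at most $\eta/2$. Matching as much mass as possible within each set, we get
$$\cW_2^2(\nu,g)\le\frac{\eta^2}4+2R^2\sum_Q|\nu(Q)-g(Q)|+2\int_{|v|>R}|v|^2(\nu+g)(dv).$$
Choose $R^2=16m_4(g)/\eta^2$, or any larger value, and use Chebyshev's inequality.
\end{proof}

\section{The coupling}\label{s4}

\subsection{The setting}
A square integrable pair $(\bV_0,\bW_0)$ is called \emph{admissible} if $W_0^1,\dots,W_0^N$ are independent and the average of their laws is $f_0$. We fix such a pair, independent of the $B^{ij}$.

The martingale part of $\bV$ has bracket $\bA(\bV_t)$. On an extension of the filtered probability space, it can therefore be written as $\int\bA(\bV_t)^{1/2}d\mathbf B_t$, where $\mathbf B=(B^1,\dots,B^N)$ is a $3N$-dimensional Brownian motion \cite[Section II.7]{iw}. Let $W^i$ solve \eqref{sde}, driven by $B^i$ and starting from $W^i_0$. These processes are independent, and the average of their laws at time $t$ is $f_t$. We set
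$$\nu_t=\frac1N\sum_i\delta_{W^i_t},\qquad Z^i_t=V^i_t-W^i_t,\qquad D_t=\frac1N\sum_i|Z^i_t|^2\ge\cW_2^2(\mu_t,\nu_t).$$
Assume that $q\ne4$, and put $u=\E[D_0]+\e_N$, where
$$\e_N=\begin{cases}N^{-1}&\text{if }q>4+2\gamma,\\ N^{-1/2}&\text{if }4<q\le4+2\gamma,\\ N^{-(q-2)/q}&\text{if }2<q<4.\end{cases}$$
The following estimate is proved in Sections \ref{s5} to \ref{s8}.

\begin{prop}\label{key}
For all $N\geq2$ and all admissible pairs, $\sup_{t\ge0}\E[D_t]\le Cu$.
\end{prop}

\subsection{The conserved quantities}
Let $\Delta(g)=|\int v\,g(dv)|^2+(\sqrt{m_2(g)}-\sqrt3)^2$. Then $\Delta(\mu_t)$ does not depend on $t$, and $\Delta(\mu_t)\le2\Delta(\nu_t)+4D_t$. We have $(\sqrt x-\sqrt3)^2\le|x-3|\wedge|x-3|^2$. Lemma \ref{lln} with $r=(q/2)\wedge2$ thus shows that
\begin{equation}\label{cons}
\E[\Delta(\nu_t)]\le C\e_N,\qquad\E[\Delta(\mu_t)]\le Cu.
\end{equation}
Since $m_2(g)\le6+2\Delta(g)$ and $D_t\le2m_2(\mu_t)+2m_2(\nu_t)$, any event $A$ satisfies
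\begin{equation}\label{bad}
\E[\ind_AD_t]\le C(\Pr(A)+u).
\end{equation}
Note also that $\Delta(g)\le1$ implies $m_2(g)\le8$.

\subsection{A central inequality}
We often omit the time index. Let $\beta_i=b(\mu,V^i)-b(f,W^i)$. Let $\Lambda_i$ be the norm of the $i$-th block row of $\bA(\bV)^{1/2}-\mathrm{diag}(\raa(f,W^j))_{j\le N}$. Then $|Z^i|^2$ has drift $2Z^i\cdot\beta_i+\Lambda_i^2$ and bracket at most $4|Z^i|^2\Lambda_i^2$.

\begin{lem}\label{central}
There are $e_i\ge0$ with $\sum_ie_i^2\le216\,m_{2+\gamma}(\mu)$ such that
\begin{align*}
2Z^i\cdot\beta_i+\tfrac65\Lambda_i^2\le&-\kappa(\mu,V^i,W^i)|Z^i|^2+2Z^i\cdot b(\mu-f,W^i)\\
&+24\|\raa(\mu,W^i)-\raa(f,W^i)\|^2+24e_i^2 .
\end{align*}
\end{lem}

\begin{proof}
Let $e_i$ be the norm of the $i$-th block row of $\bA(\bV)^{1/2}-\bD(\bV)^{1/2}$, so that Lemma \ref{decouple} bounds $\sum_i e_i^2$. We have $\Lambda_i\le x+y$, where
$$x=\|\raa(\mu,V^i)-\raa(\mu,W^i)\|,\qquad y=\|\raa(\mu,W^i)-\raa(f,W^i)\|+e_i.$$
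Use $\frac65(x+y)^2\le\frac43x^2+12y^2$ and Lemma \ref{contr}.
\end{proof}

\section{Bounded time intervals}\label{s5}

\begin{prop}\label{finite}
For all $T>0$, $\sup_{[0,T]}\E[D_t]\le C_Tu$.
\end{prop}

\begin{proof}
By \eqref{bad} and since $u\ge1/N$, we may assume that $N$ is larger than a constant. Set $\theta_t=(1+m_{2+2\gamma}(f_t))^{1/2}$. Then $m_{2+\gamma}(f_t)\le2\theta_t$. Since $q>2$, \eqref{create} gives $\int_0^T\theta_tdt\le C_T$; this is obvious if $\gamma=0$.

\step1 Let $\cE_t=\E\int\|\raa(\nu_t,w)-\raa(f_t,w)\|^2\nu_t(dw)$. We show that $\int_0^T\cE_tdt\le C_T\e_N$.

Suppose first that $q>4+2\gamma$. Put $\Phi(w,z)=a(w-z)a(f_t,w)^{-1/2}$. Lemmas \ref{roots}-(iii) and \ref{lln} give $\cE_t\le CN^{-1}f_t^{\otimes2}(\|\Phi\|^2)$. Now
$$\|\Phi(w,z)\|^2=|w-z|^{2+\gamma}\,\Tr\big(a(f_t,w)^{-1}a(w-z)\big),$$
and the integral of this trace against $f_t(dz)$ equals $3$. We separate the cases $|w-z|\le\ell$ and $|w-z|>\ell$, and use Lemma \ref{ellip} in the second one:
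$$N\cE_t\le C\ell^{2+\gamma}+C(t\wedge1)^{-1}\ell^{-(q-4-2\gamma)}.$$
With $\ell=(t\wedge1)^{-1/4}$, the right-hand side is locally integrable.

In the other cases, we use Lemmas \ref{roots}-(i) and \ref{lln}: for $r\in[1,2]$,
$$\cE_t\le CN^{-1+1/r}m_{(2+\gamma)r}(f_t)^{1/r}.$$
If $4<q\le4+2\gamma$, take $r=2$ and use \eqref{create}. If $q<4$ and $\gamma=0$, take $r=q/2$. If $q<4$ and $\gamma>0$, \eqref{create} gives
$$\cE_t\le C_TN^{-1+1/r}t^{-1+(q-2r)/(\gamma r)}\qquad\text{whenever }(2+\gamma)r\ge q.$$
Use this with some such $r\in[1,q/2)$ for $t\le N^{-\gamma/q}$, and with $r=2$ for larger $t$. Both integrals are at most $C_TN^{-1+2/q}$.

\step2 Let $\tau=\inf\{t:D_t\ge1\}$ on $\{\Delta(\mu_0)\le1\}$, and $\tau=0$ elsewhere. Set $s_i=2+|Z^i|^2+|W^i|^2$ and $\rho_i=s_i^{\gamma/2}\in[1,\sqrt{s_i}]$. Before $\tau$, we have $m_2(\mu)\le8$ and $m_2(\nu)\le18$, whence
$$\frac1N\sum_is_i\le21,\qquad\kappa(\mu,V^i,W^i)\ge\tfrac12(|V^i|^\gamma+|W^i|^\gamma)-m_\gamma(\mu)\ge\frac{\rho_i}4-4.$$
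For $\alpha\in(0,1/25]$ and $R\ge2$, to be chosen, let $\omega(s)=(Rs/(R+s))^\alpha$. On $[2,\infty)$, this function is concave, $0\le s\omega'\le\alpha\omega$ and $1\le\omega\le\sqrt s\wedge R$. Moreover, $\omega(s)\ge(R/2)^\alpha$ for $s\ge R$. We study
$$H_t=\frac1N\sum_i\omega(s_i)|Z^i|^2,\qquad\text{which satisfies }D_t\le H_t\le RD_t.$$

By \eqref{ident}, $|W^i|^2$ has drift at most $C(\rho_i+\theta)$ and bracket at most $C|W^i|^2(\rho_i+\theta)$. The joint bracket of $|Z^i|^2$ and $s_i$ is thus at most $5s_i\Lambda_i^2+C(\rho_i+\theta)|Z^i|^2$. Put $\omega_i=\omega(s_i)+|Z^i|^2\omega'(s_i)\in[\omega(s_i),2\omega(s_i)]$. We apply It\^o's formula and drop the term containing $\omega''$. The drift of $\omega(s_i)|Z^i|^2$ is at most
$$\omega_i\big[2Z^i\cdot\beta_i+\tfrac65\Lambda_i^2+C_0\alpha(\rho_i+\theta)|Z^i|^2\big],$$
where $C_0$ is universal. Fix $\alpha$ such that $C_0\alpha\le1/8$. By Lemma \ref{central}, before $\tau$, the drift of $H$ is at most
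$$-\frac1{8N}\sum_i\omega_i\rho_i|Z^i|^2+CR\theta D+I_1+I_2+I_3+CRI_4,$$
where
\begin{gather*}
I_1=\frac2N\sum_i\omega_i|Z^i||b(\mu-\nu,W^i)|,\qquad I_2=\frac{48}N\sum_i\omega_i\|\raa(\mu,W^i)-\raa(\nu,W^i)\|^2,\\
I_3=\frac{24}N\sum_i\omega_ie_i^2,\qquad I_4=\int\big(\theta^{-1}|b(\nu-f,w)|^2+\|\raa(\nu,w)-\raa(f,w)\|^2\big)\nu(dw).
\end{gather*}

\step3 Put $\tilde D=N^{-1}\sum_j\rho_j|Z^j|^2$. We have $|W^i-V^j|^\gamma+|W^i-W^j|^\gamma\le C(\rho_i+\rho_j)$. By \eqref{lip} and \eqref{convex}, before $\tau$,
\begin{gather*}
I_1\le\frac{CR}{N^2}\sum_{i,j}(\rho_i+\rho_j)|Z^i||Z^j|\le CRD,\qquad
I_2\le\frac C{N^2}\sum_{i,j}\sqrt{s_i}(\rho_i+\rho_j)|Z^j|^2\le C_1\tilde D,\\
I_3\le CRN^{-1}m_{2+\gamma}(\mu)\le CRN^{-1}(m_{2+\gamma}(\nu)+\tilde D).
\end{gather*}
The constant $C_1$ does not depend on $R$. We fix $R$ such that $(R/2)^\alpha\ge8(C_1+1)$, and assume that $N\ge CR$, with the constant of the last bound. The terms of $(C_1+1)\tilde D$ with $s_j\ge R$ are absorbed by the negative term, and the others are bounded by $CD$.

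Hence the drift of $H$ is at most $C(\theta H+m_{2+\gamma}(\nu)/N+I_4)$ before $\tau$. By Lemma \ref{lln}, $\E[m_{2+\gamma}(\nu_t)/N+I_4]\le C\theta_t/N+\cE_t$. All the velocities are bounded before $\tau$. Gronwall's lemma and Step 1 then give $\E[D_{t\wedge\tau}]\le C_Tu$ for $t\le T$. Finally,
$$\Pr(\tau\le t)\le\E[\Delta(\mu_0)]+\E[D_{t\wedge\tau}]\le C_Tu,$$
and we conclude by \eqref{bad}.
\end{proof}

\section{Large times for Maxwell molecules}\label{s6}

\begin{proof}[Proof of Proposition \ref{key} when $\gamma=0$]
For $g$ with mean $\bar v$ and covariance matrix $\Sigma(g)$,
$$b(g,w)=-2(w-\bar v),\qquad a(g,w)=a(w-\bar v)+\Tr\Sigma(g)\,\Id-\Sigma(g).$$
Moreover, the integral of $L[(\cdot-\bar v)^{\otimes2}]$ against $g^{\otimes2}$ is $2\Tr\Sigma(g)\,\Id-6\Sigma(g)$. Thus $\Sigma(f_t)=\Id+e^{-6t}(\Sigma(f_0)-\Id)$, and $a(f_t,w)\ge\Id$ for $t\ge1$.

Let $\Omega_0=\{\Delta(\mu_0)\le1\}$, let $\bar v$ be the mean of $\mu_t$, which is constant, and let $\Xi_t=\Sigma(\mu_t)-\Sigma(f_t)$. Here $\kappa=1$. By Lemmas \ref{central} and \ref{roots}-(iii), on $\Omega_0$ and for $t\ge1$, the drift of $D_t$ is at most
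\begin{equation}\label{maxw}
-\tfrac12D_t+C|\bar v|^2(1+m_2(\nu_t))+C\|\Xi_t\|^2+C/N.
\end{equation}
On $\Omega_0$ we have $|\bar v|^2\le1\wedge\Delta(\mu_0)$. By \eqref{cons}, the second term has expectation at most $Cu$ on this event.

The trace of $\Xi_t$ is constant, and the drift of $\Xi_t$ is $2\Tr\Xi_0\,\Id-6\Xi_t$. By \eqref{ito}, its entries have brackets at most $C(1+m_4(\mu_t))/N$. Using Lemma \ref{mom} conditionally on $\bV_0$,
$$\E[\ind_{\Omega_0}\|\Xi_t\|^2]\le C\E\big[\ind_{\Omega_0}(\|\Xi_0\|^2+m_4(\mu_0)/N)\big]+C/N.$$
On $\Omega_0$, the variable $\|\Xi_0\|^2+m_4(\mu_0)/N$ is bounded by a constant. When $D_0\le1$, it is also bounded by
$$C\Big(D_0+\Delta(\mu_0)+\|(\nu_0-f_0)(v\otimes v)\|^2+N^{-2}\sum_i|W^i_0|^4\Big).$$
Use $1\wedge x^2\le x^r$, with $r=(q/2)\wedge2$, in each of the last terms. By Lemma \ref{lln}, $\E[\ind_{\Omega_0}\|\Xi_t\|^2]\le C(u+N^{1-r})\le Cu$.

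Integrating \eqref{maxw} and using Proposition \ref{finite} on $[0,1]$, we get $\sup_t\E[\ind_{\Omega_0}D_t]\le Cu$. The event $\Omega_0^c$ is handled by \eqref{cons} and \eqref{bad}.
\end{proof}

\section{The linearized operator}\label{s7}

In this section and the next one, $\gamma\in(0,1]$. We write $\|\cdot\|_\cM$ for the norm of $L^2(\cM)$, and
$$\cL\phi(v)=\int[L\phi(v,v_*)+L\phi(v_*,v)]\cM(dv_*).$$
The spectral theory of $\cL$ is classical, see Degond and Lemou \cite{dl}. We prove the precise form that we need.

\begin{lem}\label{spec}
There are numbers $\lambda_k\ge0$ and functions $\psi_k$, $k\ge1$, spanning a dense subspace of $H^1(\cM)$, with the following properties.

(a) If $\lambda_k=0$, then $\psi_k$ is a linear combination of $1,v_1,v_2,v_3,|v|^2$.

(b) For all $k$ and all $\eta>0$, there is $\phi\in C_c^\infty(\rd)$ such that
$$\|\nabla(\phi-\psi_k)\|_\cM+\|\nabla(\cL\phi+\lambda_k\phi)\|_\cM\le\eta.$$
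\end{lem}

\begin{proof}
\step1 Let $\bar a=a(\cM,\cdot)$. It is smooth, its derivatives of all orders are $O(\jb v^3)$, and $\bar a\ge c\Id$ by Lemma \ref{ellip}. Integrating by parts and using $a(x)x=0$, we get $b(\cM,v)=-\bar av$ and $\cL=\cA+\cK$, with
\begin{gather*}
\cA\phi=\frac1{2\cM}\diver(\cM\bar a\nabla\phi),\\
\cK\phi(v)=\frac12\int[b(v_*-v)+a(v_*-v)v_*]\cdot\nabla\phi(v_*)\cM(dv_*).
\end{gather*}
For $\phi\in H^1(\cM)$, the function $\cK\phi$ is $C^1$, and $|\cK\phi|+|\nabla\cK\phi|\le C\jb v^3\|\nabla\phi\|_\cM$. The operator $\cL$ is symmetric on $C_c^\infty\subset L^2(\cM)$, and
$$\mathfrak D(\phi):=-\cM(\phi\cL\phi)=\frac14\iint|\sigma(v-v_*)(\nabla\phi(v)-\nabla\phi(v_*))|^2\cM(dv)\cM(dv_*).$$

Let $\mathcal V$ be the completion of $C_c^\infty$ for the squared norm $\cM(\bar a\nabla\phi\cdot\nabla\phi+\phi^2)$. It embeds densely in $H^1(\cM)$, hence compactly in $L^2(\cM)$. By the bound on $\cK$, $\mathfrak D+\|\cdot\|_\cM^2$ is an equivalent squared norm on $\mathcal V$. The spectral theorem provides weak solutions $\psi_k\in\mathcal V$ to $\cL\psi_k=-\lambda_k\psi_k$, with $\lambda_k\ge0$, whose span is dense in $\mathcal V$.

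If $\lambda_k=0$, then $(\nabla\psi_k(v)-\nabla\psi_k(v_*))\times(v-v_*)=0$ a.e. Integrating against $v_{*,j}\cM(dv_*)$ for $j=1,2,3$ shows that $\nabla\psi_k$ is affine. Its linear part maps each vector to a parallel one, and is thus a multiple of $\Id$. This proves (a).

\step2 Fix $\psi=\psi_k$ and $\lambda=\lambda_k$. The function $h=\psi\cM^{1/2}$ lies in $L^2(\rd)\cap H^1_{loc}$ and solves
\begin{equation}\label{schro}
\tfrac12\diver(\bar a\nabla h)=(U-\lambda)h-\cM^{1/2}\cK\psi,\qquad U=\tfrac18\bar av\cdot v-\tfrac14\diver(\bar av).
\end{equation}
Since $\diver(\bar av)=-\diver\,b(\cM,\cdot)=O(\jb v)$, we have $U\ge c|v|^2-C$. Let $\chi$ be a smooth cutoff function and $\zeta=\jb v^{j/2}\chi(v/R)$. Then $\bar a\nabla\zeta\cdot\nabla\zeta\le C_j\jb v^{j+1}$, uniformly in $R\ge1$. Testing \eqref{schro} against $\zeta^2h$ and letting $R\to\infty$, we find
$$\int\jb v^{j+2}h^2\le C_j+C_j\int\jb v^{j+1}h^2,\qquad j\ge-1.$$
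By induction, $h$ belongs to $L^2_\infty=\bigcap_jL^2(\jb v^jdv)$.

Suppose that $w\in H^1_{loc}$ solves $\diver(\bar a\nabla w)=F_0+\diver F_1$, with $w,F_0,F_1\in L^2_\infty$. Testing against $\zeta^2w$ shows that $\nabla w\in L^2_\infty$. By interior elliptic regularity, $h\in H^3_{loc}$. We may thus apply this remark successively to $h$, to its first derivatives and to its second derivatives, differentiating \eqref{schro}. It follows that $\jb v^j\nabla^i\psi\in L^2(\cM)$ for all $j$ and all $i\le3$.

By truncation and mollification, there are $\phi_n\in C_c^\infty$ with $\|\jb v^3\nabla^i(\phi_n-\psi)\|_\cM\to0$ for $i\le3$. Then $\nabla\cA(\phi_n-\psi)$ and $\nabla\cK(\phi_n-\psi)$ tend to $0$ in $L^2(\cM)$, and (b) follows.
\end{proof}

For a signed measure $h$, let $\cF_\nu(h)=\int(|b(h,w)|^2+\|a(h,w)\|^2)\nu(dw)$.

\begin{lem}\label{modes}
Let $\epsilon>0$ and $K>0$. There are $\delta\in(0,1/5]$, $\lambda>0$, $\Gamma>0$ and finitely many functions $\phi_k\in C_c^\infty$ and numbers $\lambda_k\ge\lambda$, $k\in I$, such that the following holds. For all $\mu,\nu$ in
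$$\cU=\{g:\cW_2(g,\cM)\le\delta,\ m_6(g)\le K\},$$
setting $y_k=(\mu-\nu)(\phi_k)$ and $r_k=(\mu^{\otimes2}-\nu^{\otimes2})(L\phi_k)+\lambda_ky_k$,
$$\cF_\nu(\mu-\nu)\le\epsilon\cW_2^2(\mu,\nu)+\Gamma\big(|y|^2+\Delta(\mu)+\Delta(\nu)\big),\qquad|r|^2\le\frac{\epsilon\lambda^2}\Gamma\cW_2^2(\mu,\nu).$$
\end{lem}

\begin{proof}
\step1 Let $(X,X')$ be an optimal coupling of $\mu,\nu\in\cU$. Let $\rho$ be the law of $tX+(1-t)X'$, with $t$ uniform on $[0,1]$ and independent of $(X,X')$. Then $\cW_2(\rho,\cM)\le3\delta$, $m_6(\rho)\le K$, and for $\varphi$ of class $C^1$,
\begin{equation}\label{geo}
|(\mu-\nu)(\varphi)|^2\le\cW_2^2(\mu,\nu)\,\rho(|\nabla\varphi|^2).
\end{equation}
Consider a continuous function of several velocities, bounded by $C\prod_j\jb{v_j}^4$. By uniform integrability, its integral against any product of the measures $\mu,\nu,\rho$ tends to its integral against the product of copies of $\cM$ as $\delta\to0$, uniformly in $\mu,\nu\in\cU$.

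\step2 Let $\Phi$ be the vector of all the entries of $a$ and $b$. It is $C^1$, and $|\nabla\Phi(w-v)|\le C\jb w^2\jb v^2$. For each $w$, project $\nabla_v[\Phi(w-v)]$ in $L^2(\cM)$ on the span of $\nabla\psi_1,\dots,\nabla\psi_n$. By density and dominated convergence, we find $n$ and continuous functions $c_k(w)=O(\jb w^2)$ such that
\begin{equation}\label{proj}
\int\Big\|\nabla\Big[\Phi(w-\cdot)-\sum_{k\le n}c_k(w)\psi_k\Big]\Big\|_\cM^2\cM(dw)<\frac\epsilon2.
\end{equation}
Let $I=\{k\le n:\lambda_k>0\}$, which we may assume nonempty, and $\lambda=\min_I\lambda_k$. For $k\le n$ outside $I$, we put $\phi_k=\psi_k$. By Lemma \ref{spec}-(a), $|(\mu-\nu)(\phi_k)|^2\le C(\Delta(\mu)+\Delta(\nu))$ for these $k$. Hence there is $\Gamma$ such that, for any $\delta$ and any choice of $(\phi_k)_{k\in I}$,
$$2\int\Big|\sum_{k\le n}c_k(w)(\mu-\nu)(\phi_k)\Big|^2\nu(dw)\le\Gamma\big(|y|^2+\Delta(\mu)+\Delta(\nu)\big).$$
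We now choose $(\phi_k)_{k\in I}$ by Lemma \ref{spec}-(b), so that \eqref{proj} still holds with $\phi_k$ in place of $\psi_k$ and so that $\sum_I\|\nabla(\cL\phi_k+\lambda_k\phi_k)\|_\cM^2<\epsilon\lambda^2/\Gamma$.

\step3 Apply \eqref{geo} to $\varphi=\Phi(w-\cdot)-\sum_{k\le n}c_k(w)\phi_k$ and integrate against $\nu(dw)$. By Step 1, the first inequality holds for $\delta$ small.

Next, with $g=(\mu+\nu)/2$, we have $r_k=(\mu-\nu)(\varphi_k)$, where
$$\varphi_k(v)=\int[L\phi_k(v,w)+L\phi_k(w,v)+\lambda_k\phi_k(v)]g(dw).$$
The $v$-gradient of the integrand is continuous and $O(\jb w^3\jb v^2)$. By Step 1, $\rho(|\nabla\varphi_k|^2)$ tends to $\|\nabla(\cL\phi_k+\lambda_k\phi_k)\|_\cM^2$ as $\delta\to0$. By \eqref{geo}, the second inequality holds for $\delta$ small.
\end{proof}

\section{Large times for hard potentials}\label{s8}

\subsection{Near equilibrium}
The constants in the next three lemmas depend only on $\gamma$.

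\begin{lem}\label{local}
There is $\delta>0$ with the following property. Let $2\le t_0\le t$ be such that $\cW_2(f_s,\cM)\le\delta/2$ on $[t_0,t]$, and let $\Omega_0=\{\Delta(\mu_0)\le\delta_0\}$ with $\delta_0\le1$. Then
$$\E[\ind_{\Omega_0}D_t]\le C\Big(\E[D_{t_0}]+\frac1N+\sup_{s\in[t_0,t]}\Pr\big(\Omega_0,\ \cW_2(\mu_s,\cM)>\delta\big)\Big).$$
\end{lem}

\begin{proof}
\step1 For $s\ge1$, the moments of $f_s$ are bounded in terms of $\gamma$. Lemma \ref{ellip}, applied from time $1$, gives $a(f_s,\cdot)\ge c\Id$ for $s\ge2$. By Lemmas \ref{mom} and \ref{lln}, we can fix $K$ such that for $s\ge1$,
\begin{equation}\label{tails}
\E[\ind_{\Omega_0}(m_6(\mu_s)-K+1)_+^2]+\E[(m_6(\nu_s)-K+1)_+^2]\le C/N.
\end{equation}
If $\cW_2(\mu,\cM)\le1/5$, then $\mu$ gives mass at most $1/2$ to each ball of radius $1/2$, whence $\kappa(\mu,\cdot,\cdot)\ge1/4$. In this case, Lemmas \ref{central} and \ref{roots}-(iii) show that the drift of $D$ is at most
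\begin{equation}\label{dD}
-\tfrac18D+C_1\cF_\nu(\mu-\nu)+C_1\cF_\nu(\nu-f)+Cm_{2+\gamma}(\mu)/N.
\end{equation}
We apply Lemma \ref{modes} with this $K$ and with $\epsilon=1/(144C_1)$, and we set $G_s=\{\mu_s,\nu_s\in\cU\}$.

\step2 For $k\in I$, let $Y_k=(\mu-f)(\phi_k)=y_k+(\nu-f)(\phi_k)$. By \eqref{ito}, its drift is $-\lambda_kY_k+r_k+\ell_k$, where
$$\ell_k=\lambda_k(\nu-f)(\phi_k)+(\nu^{\otimes2}-f^{\otimes2})(L\phi_k).$$
On $G_s$, its bracket is at most $C/N$. So the drift of $|Y|^2$ is at most $-\lambda|Y|^2+2\lambda^{-1}(|r|^2+|\ell|^2)+C/N$ on this event. Set $H=D+4C_1\Gamma\lambda^{-1}|Y|^2$. By \eqref{dD} and Lemma \ref{modes}, on $G_s$, the drift of $H$ is at most
$$-(\tfrac18-9C_1\epsilon)D-2C_1\Gamma|Y|^2+C\mathcal R\le-cH+C\mathcal R,$$
where
$$\mathcal R=\cF_\nu(\nu-f)+|\ell|^2+\sum_{k\in I}|(\nu-f)(\phi_k)|^2+\Delta(\mu)+\Delta(\nu)+N^{-1}.$$
We have $\Delta(\mu_s)\le2\Delta(\nu_{t_0})+4D_{t_0}$. By Lemma \ref{lln}, both $\E[\mathcal R_s]$ and $\E[H_{t_0}]$ are at most $C(\E[D_{t_0}]+1/N)$.

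\step3 Outside $G_s$, Lemma \ref{central} and \eqref{ito} still bound the sum of $cH$ and of the drift of $H$ by $C(1+m_6(\mu_s)+m_6(\nu_s))$. Since $(x-K)_+\le(x-K+1)_+^2$, \eqref{tails} shows that the expectation of this quantity on $\Omega_0\setminus G_s$ is at most $C\Pr(\Omega_0\setminus G_s)+C/N$. By \eqref{tails} and Lemma \ref{lln}-(ii),
$$\Pr(\Omega_0\setminus G_s)\le\Pr(\Omega_0,\ \cW_2(\mu_s,\cM)>\delta)+C/N.$$
On $\Omega_0$ the process $\bV$ is bounded, and $\bW$ has bounded moments of all orders after time $1$. The local martingales are therefore martingales. It remains to integrate the resulting differential inequality for $\E[\ind_{\Omega_0}H_s]$.
\end{proof}

\subsection{Return to equilibrium}

\begin{lem}\label{unif}
As $t\to\infty$, $\cW_2(g_t,\cM)$ tends to $0$, uniformly over all the solutions $g$ whose initial condition is normalized and has a moment of some order larger than $2$.
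\end{lem}

\begin{proof}
\step1 Let $f,g$ be two such solutions, and let $(V^i_0,W^i_0)$ be i.i.d. optimal couplings of $g_0$ and $f_0$. Apply Proposition \ref{finite} first with the solution $g$ and the pair $(\bV_0,\bV_0)$. Together with \cite[Theorem 1]{fg0}, it gives $\E[\cW_2^2(\mu_t,g_t)]\to0$ as $N\to\infty$, locally uniformly in $t$. Applying it next with $f$ and $(\bV_0,\bW_0)$, and letting $N\to\infty$,
\begin{equation}\label{lipT}
\sup_{[0,T]}\cW_2(f_t,g_t)\le C_T\cW_2(f_0,g_0),
\end{equation}
where $C_T$ depends on $f_0$ only through a moment bound.

\step2 Take $f\equiv\cM$ and let $N\to\infty$ in Lemma \ref{local}, with $t_0=2$ and $\delta_0=1$. Since $\Pr(\Omega_0)\to1$, we get $\cW_2(g_t,\cM)\le C_2\cW_2(g_0,\cM)$ as long as $\sup_{[2,t]}\cW_2(g_s,\cM)\le\delta/2$. By \eqref{lipT}, we may assume that this also holds on $[0,2]$. The map $t\mapsto g_t$ is continuous for $\cW_2$. Hence $\cW_2(g_0,\cM)<\delta/(2C_2)$ implies $\sup_t\cW_2(g_t,\cM)\le C_2\cW_2(g_0,\cM)$.

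\step3 At time $1$, all the solutions under consideration lie in a set $\{g\text{ normalized}:m_7(g)\le C\}$, which is compact for $\cW_2$. Let $\eta<\delta/(2C_2)$. By Theorem \ref{known}, the solution issued from any point of this set is at some time at distance less than $\eta$ from $\cM$. By \eqref{lipT}, this remains true, at the same time, for the initial conditions in a neighborhood of this point. By Step 2, these solutions then stay within $C_2\eta$ of $\cM$. We conclude by taking a finite cover.
\end{proof}

We fix $T$ such that $\cW_2(g_t,\cM)\le\delta/4$ for all $t\ge T/2$ and all $g$ as in Lemma \ref{unif}.

\begin{lem}\label{return}
There is $\delta_0\in(0,1]$ such that for all $t\ge T+1$,
$$\Pr\big(\Delta(\mu_0)\le\delta_0,\ \cW_2(\mu_t,\cM)>\delta\big)\le C/N.$$
\end{lem}

\begin{proof}
We use Lemma \ref{mom} and the Markov property at time $t-T$. It suffices to prove that $\Pr(\cW_2(\mu_T,\cM)>\delta)\le C/N$ when $\bV_0$ is deterministic, $\Delta(\mu_0)\le\delta_0$ and $m_7(\mu_0)\le K_7+1$.

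Let $\bar v$ be the mean and $3\varsigma^2$ the variance of $\mu_0$. For $\delta_0$ small, $\varsigma\in[1/2,2]$ and $|\bar v|^2+3(\varsigma-1)^2\le\delta^2/4$. The process $\hat V^i_s=(V^i_{s/\varsigma^\gamma}-\bar v)/\varsigma$ solves \eqref{ps}, with other Brownian motions. Its empirical measure $\hat\mu_s$ is normalized. With $s=\varsigma^\gamma T\in[T/2,2T]$, we have $\cW_2(\hat\mu_s,\mu_T)\le\delta/2$.

Let $g$ be the solution to \eqref{LE} starting from $\hat\mu_0$. The deterministic pair $(\hat\bV_0,\hat\bV_0)$ is admissible for $g$. Proposition \ref{finite}, with $q=7$, gives $\E[D_s]\le C/N$ for the corresponding coupling. By Markov's inequality and Lemma \ref{lln}-(ii), $\Pr(\cW_2(\hat\mu_s,g_s)>\delta/4)\le C/N$. Finally, $\cW_2(g_s,\cM)\le\delta/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} when $\gamma>0$]
Use Proposition \ref{finite} up to $t_0=T+2$. For $t\ge t_0$, Lemmas \ref{local} and \ref{return} give $\E[\ind_{\Omega_0}D_t]\le Cu$, where $\Omega_0=\{\Delta(\mu_0)\le\delta_0\}$. By \eqref{cons}, $\Pr(\Omega_0^c)\le Cu$, and \eqref{bad} ends the proof.
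\end{proof}

\section{Propagation of chaos}\label{s9}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $(\bV_0,\bW_0)$ be an optimal coupling of $F^N_0$ and $f_0^{\otimes N}$. Then $\bW_t\sim f_t^{\otimes N}$. By Proposition \ref{key},
$$\cW_2^2(F^N_t,f_t^{\otimes N})\le N\E[D_t]\le C(N\E[D_0]+1),$$
and $N\E[D_0]=\cW_2^2(F^N_0,f_0^{\otimes N})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}-(i)]
Take $\bW_0\sim f_0^{\otimes N}$ independent of $\bV_0$. Relabel the particles $V^i_0$ so that $D_0=\cW_2^2(\mu_0,\nu_0)$. This does not change the law of $(\mu_t)_{t\geq0}$. By \cite[Theorem 1]{fg0},
$$\sup_t\E[\cW_2^2(\nu_t,f_t)]\le C(N^{-1/2}+N^{-(q-2)/q}).$$
We conclude by Proposition \ref{key} and the triangle inequality, used at times $0$ and $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
We may assume that $q\ne4$ and $q'\ne4$. Let $(V^i_0,W^i_0)$ be i.i.d. optimal couplings of $g_0$ and $f_0$. As $N\to\infty$, $\E[\cW_2^2(\mu_t,g_t)]\to0$. This follows from Theorem \ref{main2}-(i) after normalization, and is obvious if $g_0$ is a Dirac mass. Now let $N\to\infty$ in Proposition \ref{key}.
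\end{proof}

\section{The rate $N^{-2/3}$}\label{s10}

\subsection{A matching estimate for diffusions}\label{abs}
In this subsection, we consider an SDE $dX=\beta(t,X)dt+\Sigma(t,X)dB$ on $[0,1]\times\rd$. The coefficients are measurable, locally Lipschitz in $x$ uniformly in $t$, and $C^1$ in $x$ for $t>0$. The solution $X_{s,t}(x)$ issued from $x$ at time $s$ is assumed to be global, and continuously differentiable in $x$ in every $L^p$, with derivative $J_{s,t}(x)$. Its law is $P_{s,t}(x,\cdot)$.

We fix $\ell\ge1$ and write $U\preceq U'$ if $U\le C(\ell+|x|)^kU'$, where $C$ and $k$ do not depend on $\ell$, on $x$, on the times or on the number of points. We assume that for every $p\ge1$,
\begin{equation}\label{H}
\begin{gathered}
|\beta(t,x)|+\|\Sigma(t,x)\|\preceq1,\qquad\|\Sigma(t,x)^{-1}\|\preceq1\ \text{ if }t\ge1/2,\\
\E\big[|X_{s,t}(x)|^p+\|J_{s,t}(x)\|^p\big]\preceq1.
\end{gathered}
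\end{equation}

\begin{lem}\label{cell}
Let $h\in(0,1/2]$, $s=1-2h$ and $s'=1-h$. Let $x_1,\dots,x_m$ belong to a cube $Q$ of side $\sqrt h$ centered at $x$, and let $X^i\sim P_{s,s'}(x_i,\cdot)$ be independent. Set $\hat g=m^{-1}\sum_iP_{s',1}(X^i,\cdot)$ and $\bar g=\E[\hat g]=m^{-1}\sum_iP_{s,1}(x_i,\cdot)$. Then $\E[\cW_2^2(\hat g,\bar g)]\preceq hm^{-3/4}$.
\end{lem}

\begin{proof}
\step1 We collect three estimates. First, by \eqref{H} and the Burkholder--Davis--Gundy inequality,
\begin{equation}\label{displ}
\E|X_{r,t}(x)-x|^p\preceq(t-r)^{p/2}.
\end{equation}
Next, for $\varphi\in C^1_b$,
$$\varphi(X_{s,1}(x))-P_{s,1}\varphi(x)=\int_s^1\nabla P_{r,1}\varphi(X_{s,r}(x))\cdot\Sigma(r,X_{s,r}(x))dB_r,$$
and $\nabla P_{r,1}\varphi(x)=\E[J_{r,1}(x)^*\nabla\varphi(X_{r,1}(x))]$, so that $|\nabla P_{r,1}\varphi(x)|^2\preceq P_{r,1}|\nabla\varphi|^2(x)$. The Burkholder--Davis--Gundy and H\"older inequalities give, for $p_1>p\ge2$,
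\begin{equation}\label{poinc}
\|\varphi-P_{s,1}\varphi(x)\|_{L^p(P_{s,1}(x,\cdot))}\preceq\sqrt h\,\|\nabla\varphi\|_{L^{p_1}(P_{s,1}(x,\cdot))}.
\end{equation}
Finally, let $r\in\{s,s'\}$. The Bismut--Elworthy--Li formula \cite{el} reads
$$\nabla P_{r,1}\varphi(x)=\E[\varphi(X_{r,1}(x))\Theta],\qquad\Theta=\frac1h\int_{s'}^1\big(\Sigma(t,X_{r,t}(x))^{-1}J_{r,t}(x)\big)^*dB_t.$$
By \eqref{H}, and since $s'\geq1/2$, we have $\E|\Theta|^4\preceq h^{-2}$.

\step2 By the last estimate, the total variation distance between $P_{s,1}(y,\cdot)$ and $P_{s,1}(y',\cdot)$ is $\preceq|y-y'|/\sqrt h$ for $y,y'\in Q$. So we can cut $Q$ into $\preceq1$ pieces, within each of which any two of these laws have common mass at least $1/2$. By convexity of $\cW_2^2$, we may assume that all the $x_i$ lie in one piece.

Let $p=15/7$ and $p_1=11/5$. Put $c_i=P_{s,1}\varphi(x_i)$, and let $\eta_i$ be the left-hand side of \eqref{poinc} at $x_i$. Integrating against the common mass gives $|c_i-c_j|\le2(\eta_i+\eta_j)$. If $j$ minimizes $\eta_j$, then \eqref{poinc} and Jensen's inequality yield
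$$\|\varphi-c_j\|_{L^p(\bar g)}\le5\Big(\frac1m\sum_i\eta_i^p\Big)^{1/p}\preceq\sqrt h\,\|\nabla\varphi\|_{L^{p_1}(\bar g)}.$$
The conjugate exponents of $p$ and $p_1$ are $15/8$ and $11/6$. Let $\mathcal N=\|d\hat g/d\bar g-1\|_{L^{15/8}(\bar g)}$, which is shown in Step 3 to be well-defined and finite. Then $|(\hat g-\bar g)(\varphi)|\preceq\sqrt h\,\mathcal N\|\nabla\varphi\|_{L^{p_1}(\bar g)}$. By the Hahn--Banach theorem, $\hat g-\bar g=-\diver(\xi\bar g)$ for a vector field $\xi$ with $\|\xi\|_{L^{11/6}(\bar g)}\preceq\sqrt h\,\mathcal N$.

The curve $(1-t)\bar g+t\hat g$ thus solves a continuity equation, with a velocity whose $L^{11/6}$ norm at time $t$ is at most $(1-t)^{-5/11}\|\xi\|_{L^{11/6}(\bar g)}$. By \cite[Theorem 8.3.1]{ags}, this norm bounds its speed for $\cW_{11/6}$. Hence
\begin{equation}\label{wp}
\cW_{11/6}(\hat g,\bar g)\preceq\sqrt h\,\mathcal N.
\end{equation}

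\step3 We show that $\E[\mathcal N^{15/8}]\preceq m^{-7/8}$. Tile $\rd$ by cubes $Q'$ of side $\sqrt h$, with centers $x'$. Let $\pi_{Q'}$ be the least measure dominating $P_{s',1}(y,\cdot)$ for all $y\in Q'$. Its mass is the supremum of $\sum_j\sup_{Q'}P_{s',1}\varphi_j$ over all finite smooth partitions of unity $(\varphi_j)$.

For $\eta>0$, set $w_j=(P_{s',1}\varphi_j+\eta)^{1/4}$. By H\"older's inequality, $|\nabla w_j(y)|^4\le\E[\varphi_j(X_{s',1}(y))|\Theta|^4]$. Since $4>3$, Morrey's inequality gives
$$\sup_{Q'}w_j^4\le\frac C{|Q'|}\int_{Q'}(w_j^4+h^2|\nabla w_j|^4).$$
Summing over $j$ and letting $\eta\to0$, we get $\pi_{Q'}(\rd)\le C(\ell+|x'|)^k$.

We take densities with respect to a finite measure for which all the $\pi_{Q'}$ are absolutely continuous, and call $p(y,z)$ that of $P_{s',1}(y,\cdot)$. Since $\E[\hat g]=\bar g$, a.s. $\hat g\ll\bar g$. Let $X=X^i$ with $i$ chosen uniformly, and let $Y$ have density $p(X,\cdot)$ given $X$. Then $Y\sim\bar g$. The von Bahr--Esseen inequality, applied at each point, gives
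$$\E[\mathcal N^{15/8}]\le Cm^{-7/8}\,\E\big[(p(X,Y)/\bar g(Y))^{7/8}\big].$$
Moreover, $\E[\ind_{\{X\in Q'\}}p(X,Y)/\bar g(Y)]\le\E[\pi_{Q'}(Y)/\bar g(Y)]\le\pi_{Q'}(\rd)$. By H\"older's inequality, the expectation on the right of the last display is at most $\sum_{Q'}\pi_{Q'}(\rd)^{7/8}\Pr(X\in Q')^{1/8}$. This sum is $\preceq1$, because \eqref{displ} gives $\Pr(X\in Q')\preceq(1+|x'-x|/\sqrt h)^{-j}$ for every $j$.

\step4 By \eqref{wp}, Step 3 and Jensen's inequality, $\E[\cW_{11/6}^{11/6}(\hat g,\bar g)]\preceq h^{11/12}m^{-77/90}$. By \eqref{displ}, for any coupling of $\hat g$ and $\bar g$, the displacement has an expected moment of order $7/2$ which is $\preceq h^{7/4}$. Since $2=\frac9{10}\cdot\frac{11}6+\frac1{10}\cdot\frac72$, H\"older's inequality gives $\E[\cW_2^2(\hat g,\bar g)]\preceq hm^{-77/100}$.
\end{proof}

\begin{prop}\label{match}
Let $X^1,\dots,X^n$ be independent solutions issued from deterministic points of $[0,1]^3$, and let $\xi_t$ be their empirical measure. Then $\E[\cW_2^2(\xi_1,\xi_0P_{0,1})]\le C\ell^kn^{-2/3}$, where $C$ and $k$ depend only on the constants in \eqref{H}.
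\end{prop}

\begin{proof}
Let $t_j=1-2^{-j}$ and $g_j=\xi_{t_j}P_{t_j,1}$. Let $j_*$ be the least integer such that $2^{-j_*}\le n^{-2/3}$. By \eqref{displ}, $\E[\cW_2^2(g_{j_*},\xi_1)]\le C\ell^kn^{-2/3}$.

Fix $j<j_*$ and $h=2^{-j-1}$. Tile $\rd$ by cubes $Q$ of side $\sqrt h$ and centers $x_Q$, and let $n_Q$ be the number of particles in $Q$ at time $t_j$. We condition at time $t_j$, and use Lemma \ref{cell} and the convexity of $\cW_2^2$:
\begin{align*}
\E[\cW_2^2(g_j,g_{j+1})]&\le\frac{Ch}n\E\Big[\sum_Q(\ell+|x_Q|)^kn_Q^{1/4}\Big]\\
&\le\frac{Ch}n\E\Big[\sum_Qn_Q(\ell+|x_Q|)^{4k+12}\Big]^{1/4}\Big(\sum_Q\jb{x_Q}^{-4}\Big)^{3/4}.
\end{align*}
By \eqref{H}, the last expectation is at most $C\ell^{k'}n$. The last sum is at most $Ch^{-3/2}$. We obtain the bound $C\ell^{k'}h^{-1/8}n^{-3/4}$. The square roots of these bounds form a geometric sequence, whose sum over $j<j_*$ is at most $C\ell^{k'/2}n^{1/24-3/8}=C\ell^{k'/2}n^{-1/3}$.
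\end{proof}

\subsection{Application to the Landau process}
We now assume that all the moments of $f_0$ are finite, and constants may depend on $f_0$. The notation $X_{s,t}$, $J_{s,t}$, $P_{s,t}$ refers to \eqref{sde}. By Lemmas \ref{contr} and \ref{ellip},
\begin{equation}\label{expc}
\E|X_{s,t}(x)-X_{s,t}(x')|^2\le e^{-c(t-s)}|x-x'|^2.
\end{equation}

\begin{lem}\label{indep}
Let $x_1,\dots,x_N$ satisfy $N^{-1}\sum_i|x_i|^p\le m_p(f_0)$ for all $p\ge1$. If $f_0$ is carried by a line, assume that they lie on this line. Let $\xi_t$ be the empirical measure of independent solutions to \eqref{sde} issued from these points. Then $\sup_t\E[\cW_2^2(\xi_t,\xi_0P_{0,t})]\le CN^{-2/3}$.
\end{lem}

\begin{proof}
\step1 By \eqref{povz}, for $p\ge2$, the drift of $\jb{X_{s,t}(x)}^p$ is at most $C_p-\frac p2\jb{X_{s,t}(x)}^{p+\gamma}$. Hence $\sup_t\E[\jb{X_{s,t}(x)}^p]\le C_p\jb x^p$. A supermartingale argument also gives
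$$\E\exp\Big(\frac p2\int_s^t\jb{X_{s,r}(x)}^\gamma dr\Big)\le C_p\jb x^p\qquad\text{if }t-s\le1.$$
By \eqref{lip} and \eqref{convex}, for $C_p$ large enough, the process
$$|X_{s,t}(x)-X_{s,t}(x')|^{2p}\exp\Big(-C_p\int_s^t\big(\jb{X_{s,r}(x)}^\gamma+\jb{X_{s,r}(x')}^\gamma\big)dr\Big)$$
is a supermartingale. By the Cauchy--Schwarz inequality, the difference quotients of $x\mapsto X_{s,t}(x)$ are thus bounded in every $L^p$, polynomially in $x,x'$, for $t-s\le1$.

The coefficients are $C^1$ in space for $t>0$, since $a(f_t,\cdot)$ is then positive definite. The flow is therefore continuously differentiable in every $L^p$. By the Burkholder--Davis--Gundy inequality,
\begin{equation}\label{short}
\E\big[|X_{s,t}(x)-x|^p+\|J_{s,t}(x)-\Id\|^p\big]\le C_p\jb x^{k_p}(t-s)^{p/2}\qquad\text{if }t-s\le1.
\end{equation}

\step2 We claim that
\begin{equation}\label{onestep}
\E[\cW_2^2(\xi_{s+t},\xi_sP_{s,s+t})]\le CN^{-2/3}
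\end{equation}
if $t=1$, or if $s=0$ and $t\le1$. We choose a diagonal matrix $S$ with $\|S\|\le C\sqrt t$, and group the particles at time $s$ according to the cells $z+S[0,1)^3$, $z\in S\mathbb Z^3$. For each occupied cell, the rescaled process $Y_\tau=S^{-1}(X_{s+t\tau}-z)$, $\tau\in[0,1]$, has coefficients
$$\beta(\tau,y)=tS^{-1}b(f_{s+t\tau},z+Sy),\qquad\Sigma(\tau,y)=\sqrt tS^{-1}\raa(f_{s+t\tau},z+Sy).$$
We check in Step 3 that $S$ can be chosen so that \eqref{H} holds with $\ell=\jb z$, uniformly in $s,t,z$, and so that $\sum_z\jb z^{-4}\le Ct^{-3/2}$, the sum being over the occupied cells.

Let $n_z$ be the number of particles in the cell $z$. By Proposition \ref{match}, convexity and H\"older's inequality, the left-hand side of \eqref{onestep} is then at most
$$\frac{Ct}N\E\Big[\sum_z\jb z^kn_z^{1/3}\Big]\le\frac{Ct}N\E\Big[\sum_zn_z\jb z^{3k+8}\Big]^{1/3}(t^{-3/2})^{2/3}\le CN^{-2/3}.$$

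\step3 Suppose that $f_0$ is not carried by a line, or that $t\ge t_*$, where $t_*\in(0,1)$ is fixed below. By Lemma \ref{ellip}, $a(f_r,\cdot)\ge c\Id$ for $r\in[s+t/2,s+t]$. We take $S=\sqrt t\,\Id$, and \eqref{H} follows from \eqref{short}.

It remains to treat the case where $s=0$, $t<t_*$ and $f_0$ is carried by a line. We may assume that this line is $\rr e_1$, and we write $v=(v_1,v^\perp)$. We choose $t_*$ such that the variance of $v_1$ under $f_r$ is at least $1$ for $r\le t_*$, and we take $S=\mathrm{diag}(t,\sqrt t,\sqrt t)$. The occupied cells have $z\in t\mathbb Ze_1$, so that $\sum_z\jb z^{-4}\le C/t$.

By \eqref{short}, $\int|v^\perp|^pf_r(dv)\le C_pt^{p/2}$ for $r\le t$. Hence, at $x=z+Sy$,
$$a_{11}(f_r,x)=\int|x-v|^\gamma|x^\perp-v^\perp|^2f_r(dv)\le Ct\,\jb x\jb{y^\perp}^2.$$
It follows that $\beta$ and $\Sigma$ are bounded by a constant times a power of $\jb x+|y^\perp|$. The moments of $X$ and of $Y^\perp$ are controlled by \eqref{short}, and so, in turn, are those of $Y_1$. The derivative of the rescaled flow is $\Id+S^{-1}(J-\Id)S$. It is also controlled by \eqref{short}, since $\|S^{-1}\|\|S\|\le Ct^{-1/2}$.

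Finally, let $\tau\ge1/2$, $\zeta\in\rd$ and $A=a(f_{t\tau},x)$. Then $|\Sigma^*\zeta|=|A^{1/2}(\zeta_1/\sqrt t,\zeta^\perp)|$. Lemma \ref{ellip} gives $|\zeta_1|\le C|\Sigma^*\zeta|$. Moreover,
$$|A^{1/2}(0,\zeta^\perp)|^2\ge|\zeta^\perp|^2\int|x_1-v_1|^{2+\gamma}f_{t\tau}(dv)\ge|\zeta^\perp|^2.$$
Thus $|\zeta^\perp|\le|\Sigma^*\zeta|+|\zeta_1|\sqrt{A_{11}/t}$. This bounds $\Sigma^{-1}$ by a constant times a power of $\jb z+|y|$, and \eqref{H} is proved.

\step4 For $t>0$, let $0=s_0<s_1<\dots<s_j=t$, with $s_1\le1$ and $s_{i+1}-s_i=1$ for $i\ge1$. By \eqref{expc},
$$\cW_2(\xi_t,\xi_0P_{0,t})\le\sum_{i=1}^je^{-c(t-s_i)/2}\,\cW_2(\xi_{s_i},\xi_{s_{i-1}}P_{s_{i-1},s_i}).$$
Take $L^2$ norms and use \eqref{onestep}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main2}-(ii)]
For the upper bound, we may condition on $\bV_0$, and thus assume that it equals a deterministic $\bv$. Write an optimal coupling of $\mu_0$ and $f_0$ as $N^{-1}\sum_i\delta_{v_i}\otimes f_0^i$, and take independent variables $W^i_0\sim f_0^i$. The pair $(\bv,\bW_0)$ is admissible and $\E[D_0]=d_N$. Proposition \ref{key}, with $q=7$, gives $\E[\cW_2^2(\mu_t,\nu_t)]\le C(d_N+1/N)$.

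Let $x_i=\E[W^i_0]$. These points satisfy the assumptions of Lemma \ref{indep}, by Jensen's inequality, and $N^{-1}\sum_i\E|W^i_0-x_i|^2\le d_N$. Let $X^i$ solve \eqref{sde}, driven by $B^i$ and starting from $x_i$, and let $\xi_t$ be the empirical measure of these processes. By \eqref{expc}, both $\E[\cW_2^2(\nu_t,\xi_t)]$ and $\cW_2^2(\xi_0P_{0,t},f_t)$ are at most $d_N$. Lemma \ref{indep} and the triangle inequality give the upper bound.

For the lower bound, a union of $N$ balls of radius $N^{-1/3}$ has $\cM$-measure at most $\frac43\pi(2\pi)^{-3/2}<\frac12$. Hence $\cW_2^2(\mu_t,\cM)\ge\frac12N^{-2/3}$ a.s. Since $\cW_2(f_t,\cM)\to0$, the supremum under study is at least $\frac12N^{-2/3}$. It is also at least $d_N$, and $\max\{d_N,\frac12N^{-2/3}\}\ge\frac13(d_N+N^{-2/3})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ags} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

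\bibitem{ast} L. Ambrosio, F. Stra, D. Trevisan, A PDE approach to a 2-dimensional matching problem, \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{ay} H. Araki, S. Yamagami, An inequality for Hilbert--Schmidt norm, \emph{Comm. Math. Phys.} 81 (1981).

\bibitem{be} B. von Bahr, C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$, \emph{Ann. Math. Statist.} 36 (1965).

\bibitem{c1} K. Carrapatoso, Exponential convergence to equilibrium for the homogeneous Landau equation with hard potentials, \emph{Bull. Sci. Math.} 139 (2015).

\bibitem{c2} K. Carrapatoso, Propagation of chaos for the spatially homogeneous Landau equation for Maxwellian molecules, \emph{Kinet. Relat. Models} 9 (2016).

\bibitem{dl} P. Degond, M. Lemou, Dispersion relations for the linearized Fokker--Planck equation, \emph{Arch. Rational Mech. Anal.} 138 (1997).

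\bibitem{dt} F. Delarue, A. Tse, Uniform in time weak propagation of chaos on the torus, preprint, 2021.

\bibitem{dv1} L. Desvillettes, C. Villani, On the spatially homogeneous Landau equation for hard potentials I: existence, uniqueness and smoothness, \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{dv2} L. Desvillettes, C. Villani, On the spatially homogeneous Landau equation for hard potentials II: $H$-theorem and applications, \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{el} K. D. Elworthy, X.-M. Li, Formulae for the derivatives of heat semigroups, \emph{J. Funct. Anal.} 125 (1994).

\bibitem{flw} X. Feng, C. Liu, Z. Wang, Uniform-in-time relative entropy estimates for Kac's approximation of the Landau equation, arXiv:2608.29815.

\bibitem{fw1} X. Feng, Z. Wang, Kac's program for the Landau equation, arXiv:2506.14309.

\bibitem{fw2} X. Feng, Z. Wang, Quantitative Kac's particle approximation for the Landau equation with Coulomb interactions, arXiv:2612.05077.

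\bibitem{f} N. Fournier, Particle approximation of some Landau equations, \emph{Kinet. Relat. Models} 2 (2009).

\bibitem{fg0} N. Fournier, A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, \emph{Probab. Theory Related Fields} 162 (2015).

\bibitem{fg} N. Fournier, A. Guillin, From a Kac-like particle system to the Landau equation for hard potentials and Maxwell molecules, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017); arXiv:1510.01123.

\bibitem{fh} N. Fournier, D. Heydecker, Stability, well-posedness and regularity of the homogeneous Landau equation for hard potentials, \emph{Ann. Inst. H. Poincar\'e C} 38 (2021); arXiv:2009.12940.

\bibitem{guo} S. Guo, From Kac particles to the Landau equation with hard potentials: BBGKY hierarchy method, arXiv:2508.10697.

\bibitem{iw} N. Ikeda, S. Watanabe, \emph{Stochastic differential equations and diffusion processes}, 2nd ed., North-Holland, 1989.

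\bibitem{le} M. Ledoux, On optimal matching of Gaussian samples, \emph{Zap. Nauchn. Sem. POMI} 457 (2017).

\bibitem{lieb} E. H. Lieb, Convex trace functions and the Wigner--Yanase--Dyson conjecture, \emph{Adv. Math.} 11 (1973).

\bibitem{mm} S. Mischler, C. Mouhot, Kac's program in kinetic theory, \emph{Invent. Math.} 193 (2013).

\bibitem{n} J. Norris, A consistency estimate for Kac's model of elastic collisions in a dilute gas, \emph{Ann. Appl. Probab.} 26 (2016).

\bibitem{pe} R. Peyre, Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance, \emph{ESAIM Control Optim. Calc. Var.} 24 (2018).

\bibitem{ps} R. T. Powers, E. St\o rmer, Free states of the canonical anticommutation relations, \emph{Comm. Math. Phys.} 16 (1970).

\bibitem{r} M. Rousset, A $N$-uniform quantitative Tanaka's theorem for the conservative Kac's $N$-particle system with Maxwell molecules, preprint, 2014.

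\bibitem{tr} D. Trevisan, Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients, \emph{Electron. J. Probab.} 21 (2016).

\bibitem{v} C. Villani, On the spatially homogeneous Landau equation for Maxwellian molecules, \emph{Math. Models Methods Appl. Sci.} 8 (1998).

\end{thebibliography}

\end{document}
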